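\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{question}[lemma]{Question}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{example}[lemma]{Example}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\KK}{\mathbb K}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
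\newcommand{\cY}{\mathcal Y}
\newcommand{\cS}{\mathcal S}
\newcommand{\hvol}{\widehat{\operatorname{vol}}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\dlog}{dlog}

\begin{document}

\title{The Sarkisov program with bounded singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By theorems of Corti and Hacon--M\textsuperscript{c}Kernan, a birational map between Mori fibre spaces is a composition of Sarkisov links. The varieties in these links are terminal, but from dimension three on their Cartier indices can be arbitrarily large. We prove that every birational self-map of $\PP^n$, and more generally every birational map between $n$-dimensional $\QQ$-factorial terminal Fano varieties of Picard number one, has a factorization in which all local volumes are bounded below, and all Cartier indices are bounded above, in terms of $n$ alone. For arbitrary Mori fibre spaces we obtain a bound which depends on the two spaces but not on the map.
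\end{abstract}

\maketitle

\section{Introduction}

Varieties are defined over $\CC$ unless another field is named. A Mori fibre space $X/S$ is a $K_X$-negative extremal contraction of fibre type, where $X$ is projective, $\QQ$-factorial and terminal.

The Sarkisov program \cite{Cor95,HM13} factors a birational map between Mori fibre spaces into elementary maps called Sarkisov links. In dimension two every variety in a link is smooth, and this is what makes it possible to list the links and to find generators of the Cremona group. In higher dimension the program gives no control on the singularities beyond terminality, and even for $\PP^3$ it is a hard problem to describe generators \cite[Question 1.5]{HM13}. Weak factorization \cite{AKMW02} stays among smooth varieties, but it leaves the class of Mori fibre spaces. One is led to ask whether both features can be kept, up to a bounded index.

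\begin{question}\label{q:main}
Fix a positive integer $n$. Is there an integer $N$ such that every birational self-map of $\PP^n$ is a composition of Sarkisov links in which every variety $Y$ has $NK_Y$ Cartier?
\end{question}

We do not know a place where the question is recorded in this form. It is the counterpart, for birational maps, of the classical problem of finding standard models of Mori fibre spaces. As far as we know, the answer was not known for any $n\geq 3$.

\begin{remark}
(a) Sarkisov \cite{Sar82} showed that conic bundles have smooth standard models. Models of bounded index for del Pezzo fibrations over curves were constructed by Corti \cite{Cor96}, Koll\'ar \cite{Kol97} and Abban, Fedorchuk and Krylov \cite{AFK22}. These results produce one good model of a fibration. They do not join two good models by good links.

(b) Han, Qi and Zhuang \cite{HQZ25} used local volumes to bound Cartier indices along minimal model programs (MMPs) of general type; see also \cite{FW26}. Hashizume \cite{Has26} proved the strong form of the Sarkisov program in all dimensions. The bounds of \cite{HQZ25} depend on the pair from which the MMP starts. For the Sarkisov program this is a resolution of the given map, so they depend on the map.

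(c) The generic fibre of a link over its base belongs to a bounded family. This was observed for threefolds by Brown, Corti and Zucconi \cite[Proposition 6]{BCZ04}, and Blanc, Lamy and Zimmermann \cite{BLZ21} exploited Birkar's theorem \cite{Bir21} in the same way in all dimensions. It says nothing about special fibres, which is where the large indices occur.
\end{remark}

We answer Question \ref{q:main} affirmatively in every dimension. Call a Sarkisov link \emph{$N$-bounded} if every variety $Y$ of the link (Definition \ref{def:link}) is $\QQ$-factorial and terminal, and

(1) the local volume satisfies $\hvol(y,Y)\geq 1/N$ at every closed point $y\in Y$, and

(2) $ND$ is Cartier for every Weil divisor $D$ on $Y$.\\
Isomorphisms of Mori fibre spaces are allowed in all factorizations.

\begin{theorem}\label{thm:main}
For every positive integer $n$ there is an integer $N$ with the following property. Let $X$ and $X'$ be $\QQ$-factorial terminal Fano varieties of dimension $n$ and Picard number one. Then every birational map $X\dashrightarrow X'$ is a composition of $N$-bounded Sarkisov links. In particular this holds for every element of $\operatorname{Bir}(\PP^n)$.
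\end{theorem}

The factorization has to be chosen, since the index is unbounded already among rational threefold Mori fibre spaces.

\begin{example}
Let $\mu_p$ act on $\PP^1\times\mathbb A^2$ with weights $(1;1,-1)$. The conic bundle $(\PP^1\times \mathbb A^2)/\mu_p\to \mathbb A^2/\mu_p$ has two terminal points of index $p$. Take a projective toric compactification with no further singular points and run an MMP over the base. The result is a rational Mori fibre space containing these two points. By \cite{HM13} it occurs in a chain of links from $\PP^3$ to $\PP^3$.
\end{example}

Theorem \ref{thm:main} is a special case of the next result. Recall that a birational map of Mori fibre spaces is \emph{square} if it induces a birational map of the bases and an isomorphism of the generic fibres.

\begin{theorem}\label{thm:general}
For every positive integer $n$ there are an integer $N$ and a class of $n$-dimensional Mori fibre spaces, which we call standard, such that

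(1) every birational map between standard Mori fibre spaces is a composition of $N$-bounded Sarkisov links,

(2) every $n$-dimensional Mori fibre space over a point is standard, and

(3) every $n$-dimensional Mori fibre space is square birational to a standard one.
\end{theorem}

\begin{corollary}\label{cor:fixed}
For any two Mori fibre spaces $X/S$ and $X'/S'$ there is an integer $N'$ such that every birational map $X\dashrightarrow X'$ is a composition of $N'$-bounded Sarkisov links.
\end{corollary}

\begin{remark}
The proof uses Noetherian induction and gives no explicit value of $N$. We do not prove that $N'$ in Corollary \ref{cor:fixed} can be bounded in terms of the singularities of $X$ and $X'$ alone.
\end{remark}

We outline the proof. The generic fibre of a link is pulled back from one of finitely many families by a map $B\to T$, where $B$ is a smooth model of the base of the link. Over $T$ we can fix a chain of links once and for all. Pulling it back creates singularities such as $xy=t^a$ with $a$ unbounded. We remove them by an explicit toroidal subdivision. A single link over $T$ then breaks up into an unbounded number of steps, but each step is a wall-crossing for a $\Gm$-action whose weights are bounded. To control singularities throughout, we compare log discrepancies with Mather log discrepancies. This comparison bounds local volumes from below, and it survives both the base change and the passage to $\Gm$-quotients.

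Several tools are borrowed. Controlling indices through local volumes and linear systems follows \cite{HQZ25}. The passage from a common anticanonical system to Sarkisov links is modelled on Corti and Kaloghiros \cite{CK16}. Our subdivision is a form of Li's expanded degenerations \cite{Li01}, and the $\Gm$-action is a master space, or birational cobordism, in the sense of \cite{Tha96,Wlo00}. Birkar \cite{Bir23} used toroidalization to study fibrations with bounded generic fibres.

\section{Preliminaries}

Our terminology for pairs and the MMP is that of \cite{KM98,BCHM10}. If $Z\dashrightarrow Y$ is a birational contraction and $M$ is a divisor on $Z$, then $M_Y$ denotes its push-forward.

\subsection{Forms and valuations}

Let $\KK$ be a function field of transcendence degree $n$ over $\CC$, and put $\omega_\KK=\bigwedge^n\Omega_{\KK/\CC}$. A \emph{valuation} means $\xi=c\cdot\ord_E$, where $E$ is a prime divisor on a normal model and $c\in\QQ_{>0}$. For $m\in\ZZ$ and a form $s\in\omega_\KK^{m}$ whose divisor has coefficient $e$ along $E$, put
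$$\xi(s)=c\,(e+m).$$
If $s$ generates $\cO_X(m(K_X+\Delta))$ at the centre of $\xi$, then $\xi(s)=mA_{X,\Delta}(\xi)$, where $A_{X,\Delta}$ is the log discrepancy. The restriction of $\xi$ to a subfield is either a valuation or trivial; in the second case all its values are $0$. For a tuple $z$ of functions we write $dz=\bigwedge dz_i$ and $\dlog z=\bigwedge dz_i/z_i$.

\begin{lemma}\label{lem:forms}
Let $\xi$ be a valuation of $\KK$.

(1) If $\Bbbk\subset\KK$ has transcendence degree $n-d$, $\eta\in\omega_\Bbbk$ and $z\in(\KK^*)^d$, then $\xi(\dlog z\wedge\eta)\geq (\xi|_\Bbbk)(\eta)$. In particular $\xi(\dlog z)\geq 0$ when $d=n$.

(2) If $z_1,\dots,z_n$ are algebraically independent and $\xi(z_i)\geq0$, then $\xi(dz)>0$, and $\xi(P(z))\leq \deg P\cdot\xi(dz)$ for every nonzero polynomial $P$.

(3) For $\sigma\in\QQ$ define a valuation of $\KK(u)$ by $\xi_\sigma(\sum f_ju^j)=\min_j(\xi(f_j)+j\sigma)$. Then $\xi_\sigma(\eta\wedge\dlog u)=\xi(\eta)$ for $\eta\in\omega_\KK$.
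\end{lemma}

\begin{proof}
A logarithmic $n$-form has at most simple poles, so $\xi(\dlog z)\geq0$. Equality holds when $z_1$ is a uniformizer and the other $z_i$ have algebraically independent residues. Making such a choice in $\Bbbk$, we can write $\eta=h\dlog z'$ with $\xi(h)=(\xi|_\Bbbk)(\eta)$. This gives (1).

By the Hurwitz formula, the value of a form is unchanged by finite field extensions. So in (2), $\xi(dz)$ is the log discrepancy of $\xi|_{\CC(z)}$ over $\mathbb A^n$, and we use that $P$ has log canonical threshold at least $1/\deg P$. For (3), take $z$ as in the equality case above. Then $\xi_\sigma$ is monomial on $\CC(z,u)$, so $\xi_\sigma(\dlog z\wedge \dlog u)=0$.
\end{proof}

The local volume of an $n$-dimensional klt singularity $y\in Y$ is
$$\hvol(y,Y)=\inf_\xi A_Y(\xi)^n\vol(\xi),\qquad \vol(\xi)=\lim_{t\to\infty}\frac{n!}{t^n}\dim_\CC\cO_{Y,y}/\{f:\xi(f)\geq t\},$$
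where it suffices to take divisorial valuations centred at $y$ \cite{Li18,LX20}.

\begin{theorem}[{\cite[Corollary 1.4]{XZ21}}]\label{thm:index}
The Cartier index at $y$ of any $\QQ$-Cartier Weil divisor on $Y$ is at most $n^n/\hvol(y,Y)$.
\end{theorem}

\subsection{Sarkisov links}

\begin{definition}[cf. \cite{HM13}]\label{def:link}
Let $X/S$ and $X'/S'$ be extremal contractions of fibre type of $\QQ$-factorial projective varieties. A \emph{Sarkisov link} between them, with \emph{base} $R$, is a two-ray game over $R$ ending in these two contractions. Thus there are contractions $S\to R\leftarrow S'$ and a sequence $Y_1\dashrightarrow\cdots\dashrightarrow Y_k$ of flips, flops and antiflips of $\QQ$-factorial varieties with $\rho(Y_j/R)=2$. Each of $Y_1\to X$ and $Y_k\to X'$ is an isomorphism or an extremal divisorial contraction. The \emph{varieties of the link} are $X$, $X'$ and the $Y_j$.
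\end{definition}

Every divisor on $Y_1$ which is big over $R$ has a minimal model over $R$ among the varieties of the link. Outside finitely many rays of $N^1(Y_1/R)$, this is also its ample model.

\begin{definition}
Let $(Z,\Phi)$ be a projective $\QQ$-factorial klt pair with a morphism to a projective variety $V$. A \emph{descendant} of $(Z,\Phi)$ over $V$ is a variety obtained by finitely many steps of a $(K_Z+\Phi)$-MMP over $V$.

An \emph{output} over $V$ is a birational contraction $Z\dashrightarrow Y$ to a $\QQ$-factorial variety, with an extremal contraction $Y\to S$ of fibre type over $V$, such that the following holds for some ample $\QQ$-divisor $H$ on $Z$. The map $Z\dashrightarrow Y$ is $(K_Z+\Phi+H)$-negative, and $(K_Z+\Phi+H)_Y$ is the pull-back of a divisor on $S$ which is ample over $V$. We say that $H$ \emph{defines} the output.
\end{definition}

The next lemma is the theorem of Hacon and M\textsuperscript{c}Kernan in the form that we need. We derive it from \cite{HM13} in the appendix.

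\begin{lemma}\label{lem:HM}
Assume that $K_Z+\Phi$ is not pseudo-effective over $V$.

(1) Outputs are descendants, and the MMP over $V$ with scaling of a general ample divisor ends with an output. Let $H$ range over ample classes forming an open subset of a rational affine hyperplane in $N^1(Z)$. If $K_Z+\Phi+H$ is always pseudo-effective but not big over $V$, then a general such $H$ defines an output.

(2) Any two outputs are joined by a chain of Sarkisov links over $V$ between outputs. The varieties of each link are descendants, they are of Fano type over the base $R$ of the link, and on them $-(K+\Phi)$ is big over $R$.

(3) Let $Z\to X\to S_0\to V$ be morphisms of projective varieties, with $X$ normal, $Z\to X$ birational and $K_Z+\Phi$ not pseudo-effective over $S_0$. Suppose that over an open set $X^\circ\subset X$ we have $K_Z+\Phi\sim_{\QQ,X^\circ}G$, where the positive part $G^+$ is exceptional over $X^\circ$. Then there is an output $Y/S$ such that $S$ maps to $S_0$ and $G^+$ is contracted on $Y$.

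(4) If $\Phi=0$ and $Z$ has a birational morphism to a Mori fibre space $Y/S$ over $V$, then $Y/S$ is an output.
\end{lemma}

\subsection{Toroidal varieties}\label{ss:toroidal}

A toroidal variety $(W,D_W)$ is a projective strict toroidal embedding with reduced boundary $D_W$. We use the following facts.

(T1) Let $X\to T_0$ be a surjective morphism of projective varieties with geometrically integral generic fibre, and let $Z\subsetneq X$ be closed. There are projective birational morphisms $W\to X$ and $T\to T_0$ from smooth varieties and a compatible toroidal morphism $(W,D_W)\to(T,D_T)$, such that $D_W$ contains the preimage of $Z$ and the exceptional locus of $W\to X$ \cite[Theorem 1.1]{ADK13}. After toroidal modifications we may instead assume that $T$ is smooth, $W$ is $\QQ$-factorial and $W\to T$ is equidimensional \cite[\S4]{AK00}.

(T2) Let $W\to T$ be toroidal with geometrically integral generic fibre. Let $\beta\colon B\to T$ be any morphism from a toroidal variety with $\beta^{-1}(D_T)\subset D_B$. Then the normalization of the main component of $W\times_TB$ is toroidal over $B$. Its cones and lattices are fibre products of those of $W$ and $B$ over those of $T$. Its sheaf of relative logarithmic differentials is the pull-back of that of $W\to T$. This is base change for log smooth morphisms \cite{Kat89}; cf. \cite[\S6]{AK00}.

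(T3) Canonical log resolution of a toroidal variety is toroidal, and is induced by the canonical resolutions of the local toric models \cite[\S2.5]{ADK13}.

(T4) Let $\pi\colon S\to\hat S$ be a projective birational morphism from a normal variety to a toroidal one. If all exceptional divisors have log discrepancy $0$ for $(\hat S,D_{\hat S})$, then $\pi$ is a toroidal modification. Indeed, these divisors are toroidal valuations, and the local class groups of $\hat S$ are generated by boundary components. So, locally over $\hat S$, a $\pi$-ample divisor $H$ may be taken to be a combination of toroidal divisors. Then the sheaves $\pi_*\cO(kH)$ are monomial fractional ideals.

\section{Bounded anticanonical systems}

In this section we introduce the objects along which links will be constructed. We fix a function field $\KK$ of transcendence degree $n$.

\subsection{Systems and their models}

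\begin{definition}
An \emph{anticanonical system} of degree $m\geq 1$ on $\KK$, or \emph{system} for short, is a pair $\Sigma=(V,\cM)$. Here $V$ is a projective variety, possibly non-normal, with $\CC(V)\subset\KK$ and $\dim V<n$, and $\cM$ is a nonzero coherent $\cO_V$-submodule of the constant sheaf $\omega_\KK^{-m}$.

Let $\xi$ be a valuation with centre $v\in V$, and choose $s_0\in\cM_v$ of minimal value. Let $\cO_{\Sigma,\xi}$ be the localization of $\cO_{V,v}[\cM_v/s_0]\subset\KK$ at the centre of $\xi$. Put
$$A_\Sigma(\xi)=-\xi(s_0)/m,\qquad \widehat A_\Sigma(\xi)=\min\{\xi(dz): z_1,\dots,z_n\in\cO_{\Sigma,\xi}\}.$$

A \emph{carrier} of $\Sigma$ is a normal projective model $X$ of $\KK$, mapping to $V$, such that $A_\Sigma(E)\leq1$ for every prime divisor $E$ on $X$. Equivalently, the sections of $\cM$ are regular sections of $\cO_X(-mK_X)$. A \emph{model} of $\Sigma$ is a Mori fibre space $Y/S$ over $V$ such that $Y$ is a carrier.

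We say that $\Sigma$ is \emph{$r$-bounded} if $m\leq r$, it has a carrier, and $\widehat A_\Sigma\leq rA_\Sigma$ on all valuations.
\end{definition}

The number $\widehat A_\Sigma$ is the Mather log discrepancy \cite{dFEI08} on the image of the map given by $\cM$. By the chain rule, if $\cO_{\Sigma,\xi}$ is a localization of the algebra generated by some set, then the minimum is attained with the $z_i$ in that set. Replacing $\cM$ by a power changes neither $A_\Sigma$ nor $\widehat A_\Sigma$. For an $r$-bounded system we have $A_\Sigma>0$, by Lemma \ref{lem:forms}(2).

\begin{lemma}\label{lem:volume}
Let $Y$ be a carrier of an $r$-bounded system $\Sigma$, with $K_Y$ $\QQ$-Cartier. Then $A_\Sigma\leq A_Y$, and $\hvol(y,Y)\geq r^{-n}$ for all closed points $y\in Y$.
\end{lemma}

\begin{proof}
Let $\xi$ be a valuation, and let $k$ be such that $kmK_Y$ is Cartier. The regular section $s_0^k$ of $-kmK_Y$ vanishes along $\xi$ to order $km(A_Y-A_\Sigma)(\xi)$. This proves the first claim, and shows that $Y$ is klt.

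Now let $\xi$ be centred at $y$. Choose $z_i\in\cM_v/s_0$ with $\xi(dz)\leq rA_\Sigma(\xi)$. For a nonzero polynomial $P$ of degree at most $k$, the section $s_0^kP(z)$ is regular near $y$. By Lemma \ref{lem:forms}(2) it vanishes along $\xi$ to order at most
$$km(A_Y-A_\Sigma)(\xi)+krA_\Sigma(\xi)\leq krA_Y(\xi).$$
Hence the ideal $\{f:\xi(f)>krA_Y(\xi)\}$ has colength at least $\binom{k+n}{n}$. Letting $k\to\infty$ gives $\vol(\xi)\geq (rA_Y(\xi))^{-n}$.
\end{proof}

\begin{definition}
Two systems $(V,\cM)$ and $(V',\cM')$ are \emph{adjacent} if they have a common carrier and one of the fields $\CC(V)$, $\CC(V')$ contains the other. They are \emph{$r$-connected} if they are the ends of a chain of $r$-bounded systems in which consecutive members are adjacent.
\end{definition}

\begin{proposition}\label{prop:links}
Every $r$-bounded system has a model. Any two models of $r$-connected systems are joined by Sarkisov links all of whose varieties are terminal and have local volumes at least $r^{-n}$.
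\end{proposition}

\begin{proof}
\emph{Step 1.} Let $\Sigma=(V,\cM)$ be $r$-bounded with carrier $X$. Twist $\cM$ by an ample line bundle on $V$ so that it is globally generated. Let $M_1,\dots,M_k$ be the divisors on $X$ of general sections, and put $\Theta=\frac1{km}\sum M_i$. Then $K_X+\Theta\sim_{\QQ,V}0$.

On a log resolution $\tilde X$ of the linear system, the crepant pull-back of $\Theta$ is $\tilde\Delta+\frac1{km}\sum\tilde M_i$. Here $\tilde\Delta$ has coefficients $1-A_\Sigma(E)<1$, and the $\tilde M_i$ are general members of a free system. They are big over $V$, since $\widehat A_\Sigma$ is finite. We may assume that the components of $\tilde\Delta$ with positive coefficient are disjoint \cite[Proposition 2.36]{KM98}. For $k\gg0$ the pair $(X,\Theta)$ is then klt, and every divisor with $A_{X,\Theta}\leq1$ lies on $\tilde X$. In particular, $X$ is of Fano type over $V$.

Let $(Z,\Theta_Z)$ be a $\QQ$-factorial terminalization of $(X,\Theta)$ \cite[Corollary 1.4.3]{BCHM10}. Its exceptional divisors satisfy $A_\Sigma=A_{X,\Theta}\leq1$, so $Z$ is a carrier. It is of Fano type over $V$, hence a relative Mori dream space. Every small $\QQ$-factorial modification of $Z$ over $V$ is crepant for $K_Z+\Theta_Z$, and is therefore terminal. Every birational contraction of $Z$ over $V$ is a carrier, so Lemma \ref{lem:volume} applies to those that are $\QQ$-factorial.

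\emph{Step 2.} We join two models of $\Sigma$. A divisor on a model $Y/S$ has $A_{X,\Theta}\leq A_\Sigma\leq1$, so $Z\dashrightarrow Y$ is a birational contraction. Hence some small $\QQ$-factorial modification of $Z$ maps to $Y$ \cite{HK00}, and $Y/S$ is one of its outputs by Lemma \ref{lem:HM}(4). By Lemma \ref{lem:HM}(2), the outputs of one such modification are joined by links of the required kind. Any two modifications are related by a sequence of flips, flops and antiflips over $V$. It therefore suffices to treat one such step $Z_1\dashrightarrow Z_2$, and we may assume that $K_{Z_1}$ is non-positive on its extremal ray.

Let $\Phi$ be $\varepsilon$ times the strict transform on $Z_1$ of a general very ample divisor on $Z_2$. For small $\varepsilon>0$ the pair $(Z_1,\Phi)$ is terminal, and a given output of $(Z_1,0)$ is also an output of $(Z_1,\Phi)$. The prime divisor supporting $\Phi$ is big, so it is never contracted. Thus all descendants of $(Z_1,\Phi)$ are terminal, and its outputs are Mori fibre spaces.

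The map $Z_1\dashrightarrow Z_2$ is a $(K_{Z_1}+\Phi)$-flip. It is the first step of the MMP with scaling of $H$ for all $H$ in a nonempty open set of ample classes. For general such $H$, the rest of this MMP is an MMP with scaling of an ample divisor on $Z_2$. So it ends with an output of both $(Z_1,\Phi)$ and $(Z_2,\Phi_{Z_2})$. As $\Phi_{Z_2}$ is ample, this is an output of $(Z_2,0)$. Lemma \ref{lem:HM}(2) for $(Z_1,\Phi)$ completes the step.

\emph{Step 3.} It remains to show that two adjacent bounded systems, possibly equal, have a common model. Let $X$ be a common carrier and let $V''$ be its image in $V\times V'$. Then $\dim V''<n$, and $X$ is of Fano type over $V''$. Take a small $\QQ$-factorialization of $X$ and then a terminalization. By Lemma \ref{lem:volume} this is still a common carrier. An MMP over $V''$ turns it into a common model.
\end{proof}

\subsection{Quotients by the multiplicative group}

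Let $\Gm$ act on $\KK(u)$, trivially on $\KK$ and with weight $1$ on $u$. We identify $\omega_\KK$ with the invariant forms by $\eta\mapsto\eta\wedge\dlog u$.

Let $\cV$ be a projective $\Gm$-variety with an ample linearized $\QQ$-line bundle $\cA$. For $\theta\in\QQ$, the quotient $V_\theta$ is the Proj of the ring of sections of $\cA^j$ of weight $j\theta$. We call $\theta$ \emph{critical} if some fixed point is $\theta$-semistable; there are finitely many such values. If $\cX\to\cV$ is an equivariant morphism from a normal projective variety and $\theta$ is not critical, then the preimage of the stable locus has a normal projective geometric quotient $X_\theta$.

\begin{proposition}\label{prop:quotient}
Let $\Sigma=(\cV,\cM)$ be an invariant $r$-bounded system on $\KK(u)$ with an equivariant carrier $\cX$. Assume that

(1) at each fixed point of $\cV$, the weights on the cotangent space and on the fibre of $\cM$ have absolute value at most $r$, and

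(2) $\theta^-<\theta^+$ are non-critical values at which the general point of $\cV$ is stable.\\
Then there are $r'$-connected systems on $\KK$, defined on $V_{\theta^-}$ and $V_{\theta^+}$, with carriers $X_{\theta^-}$ and $X_{\theta^+}$. Here $r'$ depends only on $r$ and $n$.
\end{proposition}

\begin{proof}
We may assume that $r$ is an integer. Put $k=(2r)!$. For $\theta\in[\theta^-,\theta^+]$ let $\Sigma_\theta=(V_\theta,\cM_\theta)$, where $\cM_\theta$ is the sheaf of invariant sections of $\cM^{2k^2r}$.

\emph{Step 1.} Let $\theta$ be non-critical. A prime divisor $E$ on $X_\theta$ is dominated by an invariant prime divisor on $\cX$. The valuation of the latter has the form $(e\ord_E)_\sigma$ with $e\geq1$. By Lemma \ref{lem:forms}(3) we get $eA_{\Sigma_\theta}(E)\leq1$, so $X_\theta$ is a carrier of $\Sigma_\theta$. If $\theta_0$ is a neighbouring critical value, then $V_\theta$ maps to $V_{\theta_0}$, and $X_\theta$ is also a carrier of $\Sigma_{\theta_0}$. It remains to bound $\widehat A_{\Sigma_\theta}/A_{\Sigma_\theta}$ for every $\theta$.

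\emph{Step 2.} Each closed point of $V_\theta$ has an affine neighbourhood whose preimage $U$ has the following property. The algebra $\cO(U)$ and the module $\cM(U)$ are generated by finitely many eigenvectors $x_i$ and $s_l$ with weights in $[-r,r]$.

If the closed orbit over the point is a fixed point, this follows from (1) and the graded Nakayama lemma. Otherwise the orbit has a finite stabilizer, say of order $e$, and after shrinking there is a unit of weight $e$ on $U$. So it is enough to see that $e\leq r$. Consider a fixed point in the closure of the orbit in $\cV$. Some member of an eigenbasis of its cotangent space lifts to an eigenfunction which is nonzero on the orbit. Its weight is a nonzero multiple of $e$.

\emph{Step 3.} Let $\xi$ be a valuation of $\KK$ centred in such a neighbourhood. Put
$$I=\{\sigma:\xi_\sigma(x_i)\geq0\text{ for all }i\}.$$
Weights of both signs occur among the $x_i$, because the general orbit is closed in $U$. Also $\xi$ is non-negative on the invariant monomials in any two of the $x_i$. So $I$ is a nonempty compact interval.

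Choose $\sigma\in I$ maximizing the concave function $\min_l\xi_\sigma(s_l)$, and call $s_l$ active if it attains this minimum. By maximality, one of the following holds:
\begin{itemize}
\item some active $s_l$ has weight zero;
\item two active $s_l$ have weights of opposite signs;
\item an active $s_l$ and some $x_i$ with $\xi_\sigma(x_i)=0$ have weights of opposite signs.
\end{itemize}
Taking a product of powers, we obtain an invariant $s_0\in\cM^k(U)$ of minimal $\xi_\sigma$-value. The section $s_0^{2kr}$ then computes $A_{\Sigma_\theta}(\xi)$.

Let $\mathcal Z$ consist of the $x_i$ and the quotients by $s_0$ of the monomials of degree $k$ in the $s_l$. These are eigenfunctions with weights $w(z)\in[-kr,kr]$. The set
$$I'=\{\sigma:\xi_\sigma(z)\geq0\text{ for all }z\in\mathcal Z\}$$
is a nonempty compact interval. For rational $\sigma\in I'$ we have $A_\Sigma(\xi_\sigma)=A_{\Sigma_\theta}(\xi)$, and $\cO_{\Sigma,\xi_\sigma}$ is a localization of $\CC[\mathcal Z]$. Hence
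$$\varphi(\sigma):=\min_{z_0,\dots,z_n\in\mathcal Z}\xi_\sigma(dz_0\wedge\dots\wedge dz_n)\leq rA_{\Sigma_\theta}(\xi).$$
Each finite term in this minimum is affine in $\sigma$, with slope $\sum w(z_i)$.

\emph{Step 4.} Now choose a rational $\sigma\in I'$ maximizing $\varphi$. We claim that there are $p,q\in\mathcal Z$ with $w(p)>0>w(q)$ whose values are at most $\varphi(\sigma)$.

If $\sigma$ is the left end of $I'$, then some element of positive weight has value $0$. Otherwise some minimizing tuple has non-negative slope. Its weights are not all zero, since $\KK$ has transcendence degree $n$. So it contains an element of positive weight, whose value is at most $\varphi(\sigma)$ by Lemma \ref{lem:forms}(1). This gives $p$, and $q$ is found in the same way.

Let $z_0,\dots,z_n$ be a minimizing tuple. Consider the $n+2$ invariant monomials
$$p^{-w(q)}q^{w(p)},\qquad z_i^{-w(q)}q^{w(z_i)}\ \ (w(z_i)\geq0),\qquad z_i^{w(p)}p^{-w(z_i)}\ \ (w(z_i)<0).$$
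They have degree at most $2kr$. So they lie in $\cO_{\Sigma_\theta,\xi}$ and have values at most $2kr\varphi(\sigma)$. Their exponent vectors span, over $\QQ$, those of all invariant Laurent monomials in $z_0,\dots,z_n,p,q$.

Therefore $\dlog z=\eta\wedge\dlog u$, where $\eta$ is a $\QQ$-linear combination of forms $\dlog y$ and $y$ runs over $n$-tuples of these monomials. For some $y$ we have $\xi(\dlog y)\leq\xi(\eta)\leq\varphi(\sigma)$. Thus
$$\widehat A_{\Sigma_\theta}(\xi)\leq\xi(dy)\leq(1+2krn)\,rA_{\Sigma_\theta}(\xi).\qedhere$$
\end{proof}

\section{Base change of toroidal families}

The aim of this section is Theorem \ref{thm:basechange}. It says that a chain of links over a fixed base gives a bounded chain of systems after any base change.

\subsection{Expansions}

A \emph{toroidal family} is an equidimensional toroidal morphism $g\colon(W,D_W)\to(T,D_T)$ with $T$ smooth, $W$ $\QQ$-factorial and geometrically integral generic fibre. Let $d$ be its relative dimension. Write $D_W=D+D^h$, where $D$ is the reduced preimage of $D_T$.

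Fix $\Lambda=D+\Phi$, where $\Phi$ is a $\QQ$-divisor supported on $D^h$ with coefficients in $[0,1)$. The pair $(W,\Lambda-\varepsilon g^*D_T)$ is klt, so we may speak of descendants and outputs of $(W,\Lambda)$ over $T$. We write $g$ also for the morphism from a descendant to $T$.

We always work with finitely many varieties, maps and divisors over $T$. We let $T^\circ\subset T\setminus D_T$ be a dense open set over which all of them restrict to the fibres, keeping the properties that they have on the geometric generic fibre. It will be shrunk finitely many times without comment.

\begin{definition}
A \emph{base} is a smooth projective variety $B$ with a simple normal crossing divisor $D_B$ and a morphism $\beta\colon B\to T$, such that $\beta(B)$ meets $T^\circ$ and $\beta^{-1}(D_T)\subset D_B$. A constant is \emph{uniform} if it depends only on $\dim B$ and on the data over $T$. The letter $C$ denotes uniform constants.
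\end{definition}

Let $\KK$ be the function field of the main component of $W\times_TB$, and let $\xi$ be a valuation of $\KK$. It has a centre on each of our varieties over $T$, and a value on each of our $\QQ$-Cartier divisors. For a relative $m$-canonical form $s$ we put $\xi(s)=\xi(s\wedge\eta^m)$, where $\eta$ generates $\cO_B(K_B+D_B)$ at the centre of $\xi$. For a descendant $Y$ we put
$$a_Y(\xi)=\xi(s)/m,$$
where $s$ is a local generator of $\cO_Y(m(K_Y+D_Y-g^*(K_T+D_T)))$.

On a common resolution of $W$ and $Y$, the divisor $G=(K_W+\Lambda)-(K_Y+\Lambda_Y)$ is effective. For a fixed divisor $M$ on $W$ and small $\varepsilon$, the steps of $W\dashrightarrow Y$ are also negative for $K_W+\Lambda\pm\varepsilon M$. Hence
\begin{equation}\label{eq:compare}
-CG\leq M_Y-M\leq CG.
\end{equation}

Cover $W$ by finitely many open charts on which the relative logarithmic canonical sheaf has a generator $\dlog z$. Here $z_1,\dots,z_d$ are rational functions whose divisors on the chart are supported on $D_W$. If $\xi$ is centred in this chart, then
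\begin{equation}\label{eq:three}
a_Y(\xi)-\xi(\Phi_Y)=\xi(\dlog z)+\xi(D^h-\Phi)+\xi(G).
\end{equation}
By Lemma \ref{lem:forms}(1), the three terms on the right are non-negative and
\begin{equation}\label{eq:relative}
a_Y(\xi)-A_{B,D_B}(\xi|_{\CC(B)})\geq0.
\end{equation}
The left side of \eqref{eq:relative} depends on $B$ only through its generic point.

\begin{lemma}\label{lem:strata}
Let $Y$ be a descendant. Let $Y^\flat$ be the open set on which $Y\dashrightarrow W$ is an isomorphism onto an open subset of $W\setminus D^h$. Let $\tau\in T$ be a closed point lying on exactly $e$ components of $D_T$. Let $I$ be a set of components of $D_Y$ lying over these, with at least one over each.

Then every irreducible component of $Y_\tau\cap\bigcap_{E\in I}E$ meets $Y^\flat$ and has dimension $d-|I|+e$. In particular $Y\to T$ is equidimensional.
\end{lemma}

\begin{proof}
Near $\tau$, choose $H$ such that $D_T+H$ has simple normal crossings and has $\tau$ as a stratum. Then $(W,D_W+g^*H)$ is toroidal, and $W\dashrightarrow Y$ is a sequence of steps of an MMP for the lc pair $(W,\Lambda+g^*H)$.

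Components of intersections of lc centres are lc centres \cite[Theorem 9.1]{Fuj11}. So the component in question is either $Y$ or an lc centre of $(Y,\Lambda_Y+g^*H)$. The MMP does not change the discrepancy of an lc place with this centre. It is therefore an isomorphism at the generic point of the centre \cite[Lemma 3.38]{KM98}. The corresponding lc centre on $W$ is not contained in $D^h$, and it has the stated dimension because $W$ is simplicial.
\end{proof}

For each component $T_j$ of $D_T$, order the components of $g^*T_j=\sum_im_{ji}E_{ji}$, and put $L_{ji}=\sum_{i'\leq i}m_{ji'}E_{ji'}$. Given a base $B$, write $\beta^*T_j$ as an ordered sum of prime divisors, with repetitions. Let
$$0=b_{j0}\leq b_{j1}\leq\dots\leq\beta^*T_j$$
be the partial sums. Their number is not bounded.

\begin{definition}
Let $V$ be a descendant, or the image of a descendant under a contraction over $T$ through which all the $L_{ji}$ descend as $\QQ$-Cartier divisors. Fix a positive integer $\nu$ such that the $\nu L_{ji}$ are Cartier on $V$. The \emph{expansion} $V^\sharp$ is the blow-up of the main component of $V\times_TB$ along all the ideals
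$$\cO(-\nu L_{ji})+\cO(-\nu b_{jl}).$$
For a descendant $Y$, let $X_Y$ be the normalization of $Y^\sharp$. It does not depend on $\nu$.
\end{definition}

Near any point of $V^\sharp$, each $L_{ji}$ lies between two consecutive partial sums $b_{jl}\leq b_{j,l+1}$, unless $\beta^*T_j=0$, in which case $L_{ji}$ pulls back to zero.

\begin{lemma}\label{lem:cones}
The variety $X_W$ is toroidal over $B$. Consider its cones, together with their lattices and the linear functions given by the components of $D_B$ and $D^h$. Up to isomorphism they belong to a finite list, which depends only on $W\to T$ and $\dim B$.
\end{lemma}

\begin{proof}
By (T2), $X_W$ is obtained by cutting the cones $\sigma\times_\tau\RR^c_{\geq0}$ along the hyperplanes $L_{ji}=b_{jl}$. Here $\sigma$, $\tau$ and $\RR^c_{\geq0}$ are cones of $W$, $T$ and $B$.

Since $\sigma$ is simplicial, such a fibre product has the following rational coordinates: the functions $h$ given by the components of $D^h$, the coordinates $x_1,\dots,x_c$ of $\RR^c$, and the distinct partial sums $L_{ji}$ other than $0$ and $g^*T_j$. It is defined by $h\geq0$, $x\geq0$ and $0\leq L_{j1}\leq L_{j2}\leq\dots\leq\beta^*T_j$.

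A maximal cone of the subdivision is given by $b_{j,l(i)}\leq L_{ji}\leq b_{j,l(i)+1}$, with $l(i)$ non-decreasing for each $j$. Replace the coordinate $L_{ji}$ by $\lambda_{ji}=L_{ji}-b_{j,l(i)}$. The cone is now defined by inequalities of the forms
$$h\geq0,\qquad x\geq0,\qquad 0\leq\lambda_{ji}\leq x_{c(j,i)},\qquad \lambda_{ji}\leq\lambda_{j,i+1}.$$
The last inequality is needed only when $l(i)=l(i+1)$. This leaves finitely many possibilities. The $b_{jl}$ are integral forms in $x$. So in the new coordinates the lattice lies between $C\ZZ^{q}$ and $C^{-1}\ZZ^{q}$, for a uniform integer $C$, where $q$ is the dimension of the cone.
\end{proof}

\begin{lemma}\label{lem:divisors}
Let $Y$ be a descendant and let $E$ be a prime divisor on $X_Y$. If $E$ lies over $D_B$, then $a_Y(E)=0$ and $\ord_ED_B\leq C$. Otherwise $a_Y(E)=1$.
\end{lemma}

\begin{proof}
If $E$ dominates $B$, it is a divisor on the generic fibre, and the claim follows from the choice of $T^\circ$.

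Let $(y,b)$ be a closed point of $Y\times_TB$ over $\tau\in T$. Let $I$ be the set of components of $D_Y$ through $y$, and let $e$ be as in Lemma \ref{lem:strata}. Near $y$ there are only $|I|-e$ distinct sums $L_{ji}$ other than $0$ and $g^*T_j$. The latter two give invertible ideals. For one fixed $L_{ji}$, blowing up the ideals for all $l$ gives fibres of dimension at most one, because the $b_{jl}$ are nested. So the fibre of $X_Y$ over $(y,b)$ has dimension at most $|I|-e$.

By Lemma \ref{lem:strata}, the fibres of $X_Y\to B$ have dimension at most $d$, and their parts over $Y\setminus Y^\flat$ have dimension less than $d$. Hence a non-dominant $E$ maps onto a divisor of $B$, and its generic point lies over $Y^\flat$. There $X_Y$ agrees with $X_W$, and its boundary is the preimage of $D_B$. The claim follows from (T2) and Lemma \ref{lem:cones}.
\end{proof}

From now on we take $\nu$ to be at least the constant in Lemma \ref{lem:divisors}. Then
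\begin{equation}\label{eq:carrier}
a_Y(E)+\ord_E(D_B)/\nu\leq1\quad\text{for every prime divisor $E$ on $X_Y$.}
\end{equation}

\subsection{The system of an expansion}

Let $Y$ be a descendant and let $f\colon Y\to V$ be a contraction over $T$ with $\dim V<\dim Y$. Assume that $-(K_Y+\Lambda_Y)$ is $f$-ample and that all components of $D_Y$ descend to $V$. Every output satisfies these conditions. Choose a multiple $m$ of $\nu$ such that
$$\cL=\cO_Y\bigl(-m(K_Y+\Lambda_Y-g^*(K_T+D_T))\bigr)$$
is an $f$-very ample line bundle.

Let $\cM$ be the sheaf on $V^\sharp$ generated by the products of pulled-back sections of $f_*\cL$ with sections of $\cO_B(-m(K_B+(1-1/\nu)D_B))$. Put $\Sigma(Y/V,B)=(V^\sharp,\cM)$. For this system,
\begin{equation}\label{eq:A}
A_\Sigma(\xi)=a_Y(\xi)-\xi(\Phi_Y)+\xi(D_B)/\nu.
\end{equation}

\begin{proposition}\label{prop:bounded}
The system $\Sigma=\Sigma(Y/V,B)$ is $r$-bounded for a uniform $r$, and $X_Y$ is a carrier.

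If $V=T$ and $\Phi=0$, then for every $\xi$ there are $y_1,\dots,y_d$ in the local ring of $Y$ at the centre of $\xi$ such that
\begin{equation}\label{eq:frame}
\xi(\dlog y)+\textstyle\sum_p\xi(y_p)\leq Ca_Y(\xi).
\end{equation}
\end{proposition}

\begin{proof}
The variety $X_Y$ is a carrier by \eqref{eq:carrier}. Fix $\xi$ and put $A=A_\Sigma(\xi)$. The ring $\cO_{\Sigma,\xi}$ receives the local rings of $Y$, $V^\sharp$ and $B$ at the centres of $\xi$. Choose a chart of $W$ containing the centre of $\xi$, with functions $z_1,\dots,z_d$.

Let $P$ be a component of some $\operatorname{div}_W(z_p)$ which is not in $D$. Either $P\subset D^h$, or $P$ misses the chart. By \eqref{eq:compare}, \eqref{eq:three} and \eqref{eq:A},
$$\xi(P_Y)\leq\xi(P)+C\xi(G)\leq CA.$$
Let $x_P$ be a local equation on $Y$ of a fixed Cartier multiple of $P_Y$. Let $\ell_{ji}$ be a local equation of $\nu L_{ji}$ on $V$. A power of $z_p$ is a Laurent monomial in the $x_P$ and the $\ell_{ji}$, times a unit of the local ring of $Y$.

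Choose $l$ with $b_{jl}\leq L_{ji}\leq b_{jl}+D_B$ at the centre of $\xi$ on $V^\sharp$. Let $\ell'_{ji}$ be the quotient of $\ell_{ji}$ by a local equation of $\nu b_{jl}$. Then $\ell'_{ji}$ is regular there, and $\xi(\ell'_{ji})\leq\nu\xi(D_B)\leq CA$. Moreover $\dlog\ell'_{ji}=\dlog\ell_{ji}$ as forms relative to $B$.

Thus, relative to $B$, the form $\dlog z$ is a $\QQ$-linear combination of forms $\dlog y$, where $y_1,\dots,y_d$ are chosen among the $x_P$, the $\ell'_{ji}$ and units. All of these lie in $\cO_{\Sigma,\xi}$ and have value at most $CA$. For one choice of $y$ we have $\xi(\dlog y)\leq\xi(\dlog z)\leq A$.

Finally, $\cO_B(K_B+D_B)$ has a local generator $\dlog t$, where each $t_i$ is a unit or an equation of a component of $D_B$. Hence $\xi(dy\wedge dt)\leq CA$.

If $V=T$ and $\Phi=0$, then the $\ell_{ji}$ have zero relative differential and can be omitted. The remaining estimates use only \eqref{eq:three}, which gives \eqref{eq:frame}.
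\end{proof}

Different choices of $\nu$ and $m$ give adjacent systems, so we may enlarge them when needed.

\subsection{Base change of a chain of links}

\begin{theorem}\label{thm:basechange}
Let $W\to T$ be a toroidal family such that the components of $D_W$ span $N^1(W)$. Let $Y^-/S^-$ and $Y^+/S^+$ be outputs of $(W,D)$ over $T$. Then, after shrinking $T^\circ$, there is a uniform $r$ such that $\Sigma(Y^-/S^-,B)$ and $\Sigma(Y^+/S^+,B)$ are $r$-connected for every base $B$.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:HM}(2), we may assume that the outputs are joined by one link. Let $R$ be its base and let $Y_1$ be as in Definition \ref{def:link}. Let $\Pi^\pm\subset N^1(W)$ be the hyperplane of classes whose push-forward is trivial on the fibres of $Y^\pm\to S^\pm$. It supports the cone of classes which are pseudo-effective over $T$, and it contains the components of $D$.

\medskip
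\emph{Case 1: $\Pi^-\neq\Pi^+$.} Both hyperplanes contain the kernel of the surjection $N^1(W)\to N^1(Y_1/R)$, which has codimension two. So this kernel is $\Pi^-\cap\Pi^+$. Hence the components of $D_{Y_1}$ are numerically trivial over $R$. They descend to $R$, because $Y_1$ is of Fano type over $R$.

It follows that the components of $D^h$ span $N^1(Y_1/R)$. Let $\Phi$ be a small general effective combination of them, and put $\Lambda=D+\Phi$. The ample model of $-(K_{Y_1}+\Lambda_{Y_1})$ over $R$ is a variety $Y$ of the link. As $\Phi$ is small, $Y$ is a descendant of $(W,\Lambda)$. So $\Sigma=\Sigma(Y/R,B)$ is uniformly bounded by Proposition \ref{prop:bounded}.

Sections of $-m(K_Y+\Lambda_Y)$ over open subsets of $R$ are sections on $Y_1$. They push forward to sections of $-m(K_{Y^\pm}+D_{Y^\pm})$. Therefore $A_\Sigma(\xi)\leq a_{Y^\pm}(\xi)+\xi(D_B)/\nu$. By \eqref{eq:carrier}, both $X_{Y^-}$ and $X_{Y^+}$ are carriers of $\Sigma$. So $\Sigma$ is adjacent to the two given systems.

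\medskip
\emph{Case 2: $\Pi^-=\Pi^+=\Pi$.} We first construct a master space over $T$. Let $H^\pm$ define the two outputs, and put $M^\pm=K_W+D+H^\pm\in\Pi$. Write $M^+=M^-+cQ$ with $Q$ Cartier and $c\in\QQ_{>0}$.

Let $p\colon\cW=\PP(\cO\oplus\cO(Q))\to W$ be the projective bundle, with tautological class $\zeta$, sections $W_0$, $W_\infty$ and the fibrewise $\Gm$-action. It is a toroidal family over $T$ with boundary $p^{-1}D_W+W_0+W_\infty$. Put
$$\Lambda_\cW=p^*D+(1-\varepsilon)(W_0+W_\infty),\qquad M=p^*M^-+c\zeta.$$
Since $H^-$ and $H^+$ are ample, so is
$$M-(K_\cW+\Lambda_\cW)=p^*H^-+c\zeta+\varepsilon(W_0+W_\infty)$$
for small $\varepsilon>0$.

For $0\leq\theta\leq c$, the part of weight $\theta$ of the section ring of $M$ is the section ring of $M^-+\theta Q\in\Pi$. So $M$ is pseudo-effective but not big over $T$. Vary $M^-$ slightly in $\Pi$, and vary $c$ slightly. This does not change the two outputs, and $M$ sweeps out an open subset of a hyperplane in $N^1(\cW)$. By Lemma \ref{lem:HM}(1), we may assume that $M$ gives an output $\cY\to\cS$ of $(\cW,\Lambda_\cW)$. It is equivariant because $\Gm$ is connected.

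After adding an ample divisor from $T$, the class $M$ gives an ample linearized $\QQ$-line bundle $\cA$ on $\cS$. The general point of $\cS$ is stable for $0<\theta<c$. Fix non-critical values $\theta^-$ close to $0$ and $\theta^+$ close to $c$. The quotient of $\cS$ at $\theta^\pm$ is the ample model of $M^-+\theta^\pm Q$, which is $S^\pm$.

Let $H$ be ample on $W$ and let $t>0$ be small. The class $M+tp^*H$ is big. So $(p^*H)_\cY$ is ample over $\cS$, and the ample model of $M+tp^*H$ is $\cY$. Thus the quotient of the part of $\cY$ over the $\theta^\pm$-stable locus is the ample model of $M^-+\theta^\pm Q+tH$, which is $Y^\pm$.

Now let $B$ be a base, and order the components of $p^*D$ like those of $D$. The system $\Sigma(\cY/\cS,B)=(\cS^\sharp,\cM)$ on $\KK(u)$ is invariant and uniformly bounded, with equivariant carrier $X_\cY$.

The local ring of $\cS^\sharp$ at a fixed point is generated by that of $\cS$, that of $B$, and ratios of eigen-equations of $\nu L_{ji}$ and equations of $\nu b_{jl}$. The action on $B$ is trivial. So the weights on the cotangent space are uniformly bounded, however large the $b_{jl}$ are. The same holds for $\cM$, which is generated by the pull-back of a fixed equivariant coherent sheaf on $\cS$, multiplied by invariant forms.

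Polarize $\cS^\sharp$ by the pull-back of $\cA$ plus a sufficiently small multiple of an ample linearized bundle. By the Hilbert--Mumford criterion, $\theta^\pm$ remain non-critical, and the stable loci are the preimages of those in $\cS$. So Proposition \ref{prop:quotient} applies, with a uniform constant.

Over the stable locus, the divisors $L_{ji}$ on $\cY$ are the pull-backs of those on $Y^\pm$. So the stable part of $\cY^\sharp$ maps to $(Y^\pm)^\sharp$, and the fibres are single orbits. The induced morphism $X_{\theta^\pm}\to(Y^\pm)^\sharp$ is thus finite and birational, which shows that $X_{\theta^\pm}=X_{Y^\pm}$. Also $V_{\theta^\pm}$ is birational to $(S^\pm)^\sharp$. Hence the systems given by Proposition \ref{prop:quotient} are adjacent to $\Sigma(Y^\pm/S^\pm,B)$.
\end{proof}

\section{Proofs of main theorems}

Fix $n$. Fano varieties over a field $\Bbbk\supset\CC$ are assumed to be geometrically integral, of dimension between $1$ and $n$. We call one \emph{primitive} if it is terminal and its class group over $\Bbbk$ has rank one. The generic fibre of a Mori fibre space is primitive. A birational contraction from a primitive Fano variety to a normal projective variety is an isomorphism.

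If the generic member of a family is not primitive, then no member over some dense open set is primitive, over any field. Indeed, being terminal Fano is a constructible condition, and two numerically independent divisors on a small $\QQ$-factorialization remain independent on general fibres.

\begin{lemma}\label{lem:universal}
There are finitely many toroidal families $W_\alpha\to T_\alpha$, each with an output of $(W_\alpha,D)$ of the form $Y_\alpha\to T_\alpha$, such that every primitive Fano variety over a field $\Bbbk$ is the pull-back of some $Y_\alpha$ by a $\Bbbk$-point of $T_\alpha^\circ$.
\end{lemma}

\begin{proof}
By \cite[Theorem 1.1]{Bir21}, a fixed multiple of $-K$ embeds all canonical Fano varieties of dimension at most $n$ with bounded degree. So they are all pulled back from one family of finite type. By Noetherian induction, it suffices to treat a dense open subset of an irreducible subvariety of its base. We may assume that the generic fibre $F$ is primitive.

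Compactify and apply (T1) to get a toroidal family $W\to T$. Since $F$ is terminal, Lemma \ref{lem:HM}(3) gives an output $Y/S$ whose generic fibre over $T$ is a birational contraction of $F$. This fibre is therefore $F$, and $S\to T$ is birational. As $Y\to T$ is equidimensional, $S\to T$ is finite, hence an isomorphism.
\end{proof}

Fix these families, together with constants $\nu_\alpha$ and $m_\alpha$ which work for all bases of dimension at most $n$.

\begin{definition}
A \emph{marking} $h$ of a function field $\KK$ consists of a subfield $\Bbbk$, a $\Bbbk$-point of some $T_\alpha^\circ$, and an identification over $\Bbbk$ of $\KK$ with the function field of the fibre $F_h$ of $Y_\alpha$. It is \emph{primitive} if $F_h$ is.

Let $\KK$ have transcendence degree $n$, and let $B\to T_\alpha$ be a base whose generic point is the given $\Bbbk$-point. We call $\Sigma(h,B)=\Sigma(Y_\alpha/T_\alpha,B)$ a \emph{standard system}. A Mori fibre space is \emph{standard} if it is a model of $\Sigma(h,B)$ for some primitive $h$ and some $B$.
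\end{definition}

On $Y_\alpha$ each $L_{ji}$ equals $0$ or $g^*T_j$, so the variety underlying $\Sigma(h,B)$ is $B$ itself.

\begin{lemma}\label{lem:base}
There is an $r$ depending only on $n$ such that any two standard systems of the same marking are $r$-connected.
\end{lemma}

\begin{proof}
Consider the following move. Blow up a smooth irreducible centre $Z\subset B$, possibly a divisor, which has normal crossings with $D_B$. Let $D_{B'}$ be the union of the preimages of $D_B$ and $Z$. By principalization and weak factorization \cite[Theorem 0.3.1]{AKMW02}, any two bases for $h$ are related by such moves and their inverses. Every intermediate variety dominates one of the two given ones, so it is again a base.

It remains to treat one move, with exceptional divisor $E$. Write $\nu=\nu_\alpha$, $m=m_\alpha$, $\Sigma=\Sigma(h,B)=(B,\cM)$ and $\Sigma'=\Sigma(h,B')$. Let $\gamma_B$ be the log discrepancy function of $(B,(1-1/\nu)D_B)$. By \eqref{eq:relative} and \eqref{eq:A},
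$$A_\Sigma-\gamma_B=A_{\Sigma'}-\gamma_{B'}\geq0.$$
We have $\gamma_{B'}(\xi)=\gamma_B(\xi)-c\,\xi(E)$, where $c=\gamma_B(E)-1/\nu$ lies in $[0,n]\cap\frac1\nu\ZZ$. Also $\xi(E)\leq\nu\gamma_{B'}(\xi)$. Hence $A_\Sigma\leq(1+n\nu)A_{\Sigma'}$.

The system $\Sigma''=(B,I_Z^{mc}\cM)$ satisfies $A_{\Sigma''}=A_{\Sigma'}$ and $\widehat A_{\Sigma''}\leq\widehat A_\Sigma$. Carriers of $\Sigma$ and of $\Sigma'$ are carriers of $\Sigma''$. So $\Sigma''$ is uniformly bounded and adjacent to both.
\end{proof}

We say that two markings are \emph{$r$-connected} if all their standard systems are. The next proposition compares two markings which vary in a family.

\begin{proposition}\label{prop:family}
Let $T_0$ be a variety, and let $\KK_0$ be the function field of a geometrically integral variety over $\CC(T_0)$. Let $h_1,h_2$ be primitive markings of $\KK_0$ whose subfields contain $\CC(T_0)$. Then there are a dense open set $T^\circ\subset T_0$ and an integer $r$ with the following property. For every field-valued point of $T^\circ$ such that the pulled-back function field $\KK$ is finitely generated of transcendence degree $n$ over $\CC$, the two induced markings of $\KK$ are $r$-connected.
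\end{proposition}

\begin{proof}
We may assume that $T_0$ is projective.

\emph{Step 1: a toroidal family.} Let $h_i$ take values in $T^\circ_{\alpha_i}$. By (T1), the subfield of $h_i$ has a smooth model $S_i'$ which is toroidal over a modification $T_i'$ of $T_0$. We may assume that $S_i'$ maps to $T_{\alpha_i}$, and that its boundary contains the preimage of $D_{T_{\alpha_i}}$.

Take a smooth projective model of $\KK_0$ which maps to both $S'_i$, to both $Y_{\alpha_i}$, and to a common modification of $T'_1$ and $T'_2$. Apply (T1) to it, with a closed set containing the preimages of the $D_{T'_i}$ and a set of divisors spanning $N^1$. We get a toroidal family $W\to T$ such that the components of $D_W$ span $N^1(W)$. The divisor $D_T$ contains the preimages of the $D_{T_i'}$, because $D_W$ contains no fibre over $T\setminus D_T$.

By Theorem \ref{thm:basechange} and Lemma \ref{lem:base}, it suffices to find, for each $i$, an output $Y/S$ of $(W,D)$ such that $\Sigma(Y/S,B)$ is uniformly connected to one standard system of the marking induced by $h_i$. We now drop the index $i$.

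\emph{Step 2: the output.} Let $\hat S$ be the normalized main component of $S'\times_{T'}T$. It is toroidal over $T$ by (T2). Let $\Theta$ be the pull-back of the part of $D_{S'}$ which dominates $T'$. It is Cartier. It has no component over $D_T$, because the corresponding rays split off from the smooth cones of $S'$, and hence from the cones of $\hat S$.

Let $X$ be the normalized main component of $Y_\alpha\times_{T_\alpha}\hat S$. It is equidimensional over $\hat S$, and there is a birational morphism $W\to X$. Write $a_\alpha$ for the function $a_{Y_\alpha}$, taking a toroidal resolution of $\hat S$ as base. For $\varepsilon>0$ we have
$$K_W+D\sim_{\QQ,X}\sum_E\bigl(a_\alpha(E)+\varepsilon\ord_E\Theta-1+\mult_ED\bigr)E.$$
By Lemma \ref{lem:divisors}, a divisor on $X$ has $a_\alpha=0$ if it lies over $D_{\hat S}$, and $a_\alpha=1$ otherwise. By equidimensionality, no divisor on $X$ lies over both $\Theta$ and $D_T$. So for small rational $\varepsilon$ the positive part of the right side is exceptional over $X$.

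Lemma \ref{lem:HM}(3) gives an output $Y/S$, with a morphism $S\to\hat S$, such that
\begin{equation}\label{eq:output}
a_\alpha(E)+\varepsilon\ord_E\Theta\leq1-\mult_ED_Y\quad\text{for every prime divisor $E$ on $Y$.}
\end{equation}
In particular the generic fibre of $Y\to\hat S$ is a birational contraction of $F_h$. So it equals $F_h$, and $S\to\hat S$ is birational.

\emph{Step 3: $S\to T$ is a toroidal family.} Let $P$ be a prime divisor on $S$ with $A_{\hat S,D_{\hat S}}(P)>0$. This number is an integer, since $K_{\hat S}+D_{\hat S}$ is Cartier. Let $E$ be a divisor on $Y$ dominating $P$. By \eqref{eq:relative} and \eqref{eq:output}, we have $A_{\hat S,D_{\hat S}}(P)=1$, and $P$ lies over neither $\Theta$ nor $D_T$. So $P$ is centred in the smooth interior of $\hat S$ and has log discrepancy $1$. It is therefore not exceptional.

By (T4), $S\to\hat S$ is toroidal. The variety $S$ is $\QQ$-factorial, being the base of an output. It is equidimensional over $T$ because $Y$ is.

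\emph{Step 4: comparison after base change.} Let $B\to T$ be a base for the given point of $T^\circ$, and let $V$ be the normalization of $S^\sharp$. The Cartier divisor $\Theta'=\Theta+D_B$ on $V$ is supported on the whole boundary. By Lemma \ref{lem:cones} applied to $S\to T$, the pair $(V,\Theta')$ has local toric models in a finite list independent of $B$.

Let $B_1\to V$ be the canonical log resolution. By (T3), the pull-back of $\Theta'$ to $B_1$ has uniformly bounded coefficients. The variety $B_1$ is a base for the induced marking, which we again call $h$. From now on $a_\alpha$ refers to this base.

Let $\cL_\alpha$ be the line bundle on $Y_\alpha$ used to define standard systems. Let $\cN$ be the sheaf on $V$ generated by the products of pulled-back sections of the direct image of $\cL_\alpha$ with sections of $\cO_V(-m_\alpha(K_V+D_V))$. For an integer $k$ put $\Sigma=(V,\cN^k(\Theta'))$. As $B_1\to V$ is log crepant,
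$$A_\Sigma(\xi)=a_\alpha(\xi)+\xi(\Theta')/(km_\alpha).$$
We claim that, for a uniform large $k$, this system is uniformly bounded and adjacent to both $\Sigma(h,B_1)$ and $\Sigma(Y/S,B)$.

First, the carrier $X_{Y_\alpha}$ of $\Sigma(h,B_1)$ is a carrier of $\Sigma$. This follows from Lemma \ref{lem:divisors} and the bound on $\Theta'$.

Second, \eqref{eq:output} is an inclusion of sheaves of log pluri-anticanonical forms over $\hat S$, and it restricts to the fibres over $T^\circ$. The relative log canonical sheaf of $V\to B$ is the pull-back of that of $\hat S\to T$. Hence $a_\alpha(\xi)+\varepsilon\xi(\Theta)\leq a_Y(\xi)$ for all valuations $\xi$ of $\KK$. By \eqref{eq:carrier}, $X_Y$ is a carrier of $\Sigma$ once $1/(km_\alpha)\leq\min\{\varepsilon,1/\nu\}$.

Finally, the finiteness of the local models shows that $\cO_V(K_V+D_V)$ is locally generated by a form $\dlog t$, where the $t_i$ are regular and $\operatorname{div}(t_i)\leq C\Theta'$. Take $y$ as in \eqref{eq:frame} for $Y_\alpha$ and the base $B_1$. The $y_p$ and $t_i$ lie in $\cO_{\Sigma,\xi}$, and
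$$\xi(dy\wedge dt)\leq Ca_\alpha(\xi)+C\xi(\Theta')\leq C'A_\Sigma(\xi)$$
for a uniform $C'$. This proves the claim.
\end{proof}

The last ingredient is the boundedness of generic fibres of links. We need it over non-closed fields, and we prove it in the appendix.

\begin{lemma}\label{lem:genericlinks}
There are a scheme $P$ of finite type, projective families $\cX_i\to\cS_i\to P$ for $i=1,2$, and a fibrewise birational map $\cX_1\dashrightarrow\cX_2$, with the following property. Let $X_1/S_1\dashrightarrow X_2/S_2$ be a link with base $R$ given by Lemma \ref{lem:HM}(2), where $Z$ is smooth of dimension $n$ and $\Phi=0$. Then its generic fibre over $R$ is the pull-back of these data by a $\CC(R)$-point of $P$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:general}]
By a marking of a Mori fibre space $X/S$ we mean a marking of $\CC(X)$ with subfield $\CC(S)$ which identifies $F_h$ with the generic fibre. It exists by Lemma \ref{lem:universal}, and it is primitive.

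Let $h$ be primitive. By Proposition \ref{prop:links}, $\Sigma(h,B)$ has a model. The generic fibre of any model over $B$ is a birational contraction of $F_h$, hence equals $F_h$. So $h$ is a marking of that model, which proves (3). If $S$ is a point, then $B$ is a point and $X$ is itself a model, which proves (2).

For (1), we claim that there is an $r$ depending only on $n$ such that

(a) any two markings of the same Mori fibre space are $r$-connected, and

(b) the two ends of any link as in Lemma \ref{lem:genericlinks} have $r$-connected markings.

In (a), the two markings give a $\CC(S)$-point of the scheme of isomorphisms between fibres of $Y_\alpha$ and $Y_{\alpha'}$ over $T_\alpha^\circ\times T_{\alpha'}^\circ$. This scheme is of finite type, because isomorphisms preserve $-K$. In (b), the link gives a point of $P$.

In both cases we use Noetherian induction on the parameter scheme. Let $T_0$ be an irreducible locally closed subset. Over its generic point we have a function field with two fibrations; in case (a) both have base $T_0$. If one of their generic fibres is not primitive, then a dense open subset of $T_0$ contains no point that concerns us. Otherwise we have two primitive markings, which are given in case (a) and come from Lemma \ref{lem:universal} in case (b). Proposition \ref{prop:family} then handles a dense open subset of $T_0$. This proves the claim.

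Now consider a birational map between standard Mori fibre spaces $X/S$ and $X'/S'$, and use it to identify their function fields. They are models of systems $\Sigma(h,B)$ and $\Sigma(h',B')$, where $h$ and $h'$ are markings of $X/S$ and $X'/S'$. Apply Lemma \ref{lem:HM}(2),(4) on a common resolution to factor the map into links. By (a) and (b), applied along this chain, $h$ and $h'$ are $r$-connected.

Proposition \ref{prop:links} now gives a new factorization of the same map, in which all varieties are terminal and all local volumes are at least $r^{-n}$. By Theorem \ref{thm:index}, all local Cartier indices are at most $(nr)^n$. We may take $N=((nr)^n)!$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Combine parts (1) and (2) of Theorem \ref{thm:general}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:fixed}]
By Theorem \ref{thm:general}(3) and Lemma \ref{lem:HM}, we can fix chains of links from $X/S$ and from $X'/S'$ to standard Mori fibre spaces. These finitely many links are $N'$-bounded for some multiple $N'$ of $N$. Any birational map $X\dashrightarrow X'$ is the composition of the first chain, a map between the two standard spaces, and the inverse of the second chain. Apply Theorem \ref{thm:general}(1) to the middle map.
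\end{proof}

\appendix
\section{Proofs of Lemmas \ref{lem:HM} and \ref{lem:genericlinks}}

\begin{proof}[Proof of Lemma \ref{lem:HM}]
For (1) and (2), add to $\Phi$ the pull-back of a general, sufficiently ample divisor on $V$. By the bound on lengths of extremal rays, this reduces us to the case where $V$ is a point.

Let $H$ vary in a full-dimensional rational polytope of ample classes. The results of \cite[\S3]{HM13} are stated for smooth varieties, but they apply here. Indeed, take a log resolution $p\colon Z'\to Z$ and a klt boundary $\Phi'$ with $K_{Z'}+\Phi'=p^*(K_Z+\Phi)+E$, where $E$ is exceptional and positive on every exceptional divisor. The classes $p^*H-E'$, with $E'$ in a suitable open set of small exceptional divisors, are ample and fill a full-dimensional set. They give the same ample models as $K_Z+\Phi+H$.

By \cite[Theorem 3.3, Lemmas 3.5 and 3.6]{HM13}, the region where $K_Z+\Phi+H$ is pseudo-effective is divided into finitely many rational chambers, whose models are descendants. The outputs correspond to those facets of chambers which lie on the boundary of the pseudo-effective cone. This gives (1).

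For (2), let $H_1$ and $H_2$ define two outputs. Rescale each point of the segment $[H_1,H_2]$ to its pseudo-effective threshold, and choose the polytope to contain the resulting path in its interior. Cut with a general plane close to one through $0$, $H_1$ and $H_2$ \cite[Corollary 3.4]{HM13}. Walking along the boundary in this plane gives a chain of links \cite[Theorem 3.7]{HM13}. The varieties of each link are the models of the chambers around a vertex $H$, and $R$ is the ample model of $K_Z+\Phi+H$. On these varieties $K+\Phi+H$ is klt and trivial over $R$, and $H$ is big. This gives the remaining claims of (2).

For (3), write $p\colon Z\to X$. Run the MMP over $S_0$ with scaling of a general $H=H_0+kp^*H_X$, where $H_0$ and $H_X$ are ample and $k\gg0$. It ends with an output over $S_0$. This is an output over $V$, as we see by adding an ample divisor from $S_0$. The threshold $t$ tends to $0$ as $k\to\infty$, because $p^*H_X$ is big.

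Locally over $X^\circ$, choose $\Xi\geq0$ with $-\Xi-H_0$ relatively ample. Let $F\geq0$ be $\QQ$-linearly equivalent over $S_0$ to $K_Z+\Phi+tH$. Then $-(F-G+t\Xi)$ is nef over $X^\circ$, and $p_*(F-G+t\Xi)\geq0$. The negativity lemma gives $F\geq G-t\Xi$. So for small $t$, every component of $G^+$ lies in the relative stable base locus and is contracted.

For (4), take $H=\delta H_0+p^*H_Y$, where $p\colon Z\to Y$, $H_0$ is ample and $\delta$ is small. Here $H_Y$ is $-K_Y-\delta p_*H_0$ plus the pull-back of a sufficiently ample divisor on $S$. The morphism $p$ is $(K_Z+H)$-negative because $Y$ is terminal.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:genericlinks}]
Put $\Bbbk=\CC(R)$. The minimal model of $-K_{Y_1}$ over $R$ is a variety of the link, so it is terminal. The anticanonical model $F$ of its generic fibre is thus a canonical Fano variety over $\Bbbk$. By \cite{Bir21}, $F$ is pulled back from a fixed family of finite type.

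Pluri-anticanonical sections of $F$ are regular on the generic fibres of $X_1$ and $X_2$. So all divisors on these fibres have log discrepancy $1$ over $F$. Over $\bar\Bbbk$, the fibres of $X_1,S_1,X_2,S_2$ are therefore rational contractions of a $\QQ$-factorial terminalization $\tilde F$ of $F$. The variety $\tilde F$ is a Mori dream space. Its rational contractions correspond to the finitely many cones of its Mori fan \cite{HK00}.

Let $Z$ be an irreducible subvariety of the base of the fixed family. Take a terminalization of the geometric generic fibre, a resolution of it, all its rational contractions, and the semiample and exceptional divisors generating the cones of its fan. After shrinking $Z$, these spread out over a finite \'etale Galois cover $Z'\to Z$.

The fibres of the resolution are smooth and rationally connected, so their Picard groups are constant. Hence the terminalization specializes to a $\QQ$-factorial terminalization of each geometric fibre, with the same N\'eron--Severi space. The specialized cones cover its effective cone, since the classes on the boundary of their union remain non-big. So the rational contractions of every geometric fibre are exactly the specializations of the generic ones; cf. \cite[Proposition 2.8]{HX15} and \cite{CLZ25}.

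The Galois group permutes the finite set $\mathcal Q$ of quadruples of rational contractions. The quotient of $Z'\times\mathcal Q$ is finite \'etale over $Z$. By Galois descent it carries a family of quadruples, after shrinking $Z$ again. A quadruple defined over $\Bbbk$ is invariant under $\operatorname{Gal}(\bar\Bbbk/\Bbbk)$. So it gives a $\Bbbk$-point of this quotient, and it is the pull-back of the family by that point.

We keep the locus where the quadruple consists of two birational models, each with a morphism to a base. Noetherian induction on $Z$ completes the construction of $P$.
\end{proof}

\end{document}
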